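\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsfonts}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fh}{\mathfrak h}
\newcommand{\cs}{\mathsf c}
\newcommand{\sn}{\mathsf s}
\newcommand{\eps}{\varepsilon}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\vol}{vol}

\title[Stable minimal submanifolds with arbitrary topology]{Complete stable minimal submanifolds in $\mathbb R^N$ with arbitrary topology}
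\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In \cite{DZ}, Ding and Zhang showed that bounds on total curvature and volume growth leave only finitely many diffeomorphism types of complete minimal submanifolds in Euclidean space. We prove that without such bounds the only topological restriction is noncompactness, even for Morse index zero. For each $n\geq3$ there is an $N$ such that every open $n$-manifold is diffeomorphic to a properly embedded stable minimal submanifold of $\RR^N$. This follows from a Runge approximation theorem for minimal submanifolds of dimension $n\geq 3$ which keeps the underlying manifold fixed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complete minimal submanifold of Euclidean space is never compact. Under a finiteness hypothesis much more can be said about its topology. If its total curvature is finite, it is a closed manifold with finitely many points removed. This is due to Chern and Osserman \cite{CO} for surfaces and to Anderson \cite{An} in all dimensions.

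Chodosh, Ketover and Maximo \cite{CKM} obtained finitely many diffeomorphism types for complete embedded minimal hypersurfaces of dimension $3\leq n\leq 6$ with bounded index and volume growth. Song \cite{So} estimated the Betti numbers of closed minimal hypersurfaces of bounded area linearly by the index, in dimensions up to six. Recently Ding and Zhang \cite{DZ} proved a finiteness theorem in arbitrary dimension $n\geq3$ and codimension, from bounds on $\int|A|^n$ and on the volume growth. In codimension one, stability alone is already very restrictive. A complete two-sided stable minimal hypersurface of dimension $n\geq3$ has one end \cite{CSZ}, and it is flat if $n=3$ \cite{CL}.

Behind these results lies the question of which manifolds occur at all. For surfaces it has been answered by complex analysis. Alarc\'on and L\'opez \cite{AL} proved a Runge theorem for conformal minimal immersions. Alarc\'on, Forstneri\v c and L\'opez \cite{AFL1} showed that every open Riemann surface has a proper conformal minimal embedding in $\RR^5$, and they treated nonorientable surfaces in \cite{AFL2}. These works rest on the Weierstrass representation, which has no counterpart for $n\geq3$.

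In higher dimensions, examples come from symmetry \cite{HL}, from gluing constructions such as \cite{FP,AP,AM}, and from calibrations. The largest supply is given by Stein manifolds, which embed properly in $\CC^N$ and are then area-minimizing (see \cite{Fo}). But a Stein manifold is even-dimensional and orientable, and has the homotopy type of a complex of at most half its dimension. The linear analogue of the question was settled by Greene and Wu \cite{GW}, who embedded every open Riemannian manifold properly by harmonic functions. For a minimal embedding, the functions must be harmonic for the metric which they themselves induce.

We answer the question for all $n\geq3$. An \emph{open manifold} is a connected noncompact smooth manifold without boundary. It need not be orientable or of finite topological type.

\begin{theo}\label{theo.main}
For each $n\geq3$ there is $N_0=N_0(n)$ such that every open $n$-manifold admits a proper embedding in $\RR^{N_0}$ as a stable minimal submanifold. For $n\geq6$ one can take $N_0=n^5$.
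\end{theo}

Thus the Whitehead manifold, every knot complement, every exotic $\RR^4$ and every closed manifold of dimension $n\geq 3$ with one point removed is a complete stable minimal submanifold. By the Gauss equation the induced metrics have nonpositive Ricci curvature. That this condition is no obstruction by itself was shown by Lohkamp \cite{Lo}.

Theorem \ref{theo.main} is a special case of the following approximation theorem.

\begin{theo}\label{theo.runge}
Let $M$ be an open $n$-manifold, $n\geq3$, let $N\geq N_0(n)$, and let $\Omega$ be either $\RR^N$ or its open unit ball. Let $\Sigma_0\subset M$ be a smooth compact domain such that no component of $M\setminus\Sigma_0$ has compact closure. Then every minimal immersion $X_0$ of a neighborhood of $\Sigma_0$ into $\Omega$ is the smooth limit on $\Sigma_0$ of complete proper minimal embeddings $M\to\Omega$. If $X_0$ is strictly stable on $\Sigma_0$, these embeddings can be chosen stable.
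\end{theo}

In particular, every such $M$ is also a complete bounded embedded stable minimal submanifold. Complete bounded minimal surfaces go back to Jones \cite{Jo} and Nadirashvili \cite{Nad}. In $\RR^3$, by contrast, complete embedded minimal surfaces of finite topology are proper, by Colding and Minicozzi \cite{CM}. We do not determine the least possible $N_0$, and we make no claim about the volume growth of our examples.

The main step is to push the boundary $Y$ of a compact minimal submanifold outwards by a prescribed distance, with no change of topology and an arbitrarily small change in the interior. For surfaces this is done by the Riemann--Hilbert method of Alarc\'on and Forstneri\v c \cite{AF}, whose local picture is the complex curve $\zeta\mapsto(\zeta,e^\zeta)$. In its place we use a sum of rapidly rotating spirals along $Y$, as in Nash's work on isometric embeddings \cite{Na}. We take distance functions as phases and let the amplitudes grow in the outward direction. The submanifold then opens into an almost minimal cone over $Y$. The local model is explicit, and the key fact is that it is strictly stable when the wave directions are sufficiently equidistributed. This lets us invert the Jacobi operator with a loss which is only a power of $\log\lambda$, where $\lambda$ is the frequency, while the error is $O(1/\lambda)$. The final induction follows the pattern familiar from the two-dimensional theory \cite{Nad,AF,AFL1}.

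\subsection{Outline of the paper}
\begin{itemize}
\item In \S\ref{sec.pre}, we fix notation and show how to remove double points and how to add topology.
\item In \S\ref{sec.model}, we introduce the model and prove its strict stability in Theorem \ref{theo.stable}.
\item In \S\ref{sec.collar}, we push the boundary outwards in Theorem \ref{theo.collar}.
\item In \S\ref{sec.top}, we prove Theorems \ref{theo.runge} and \ref{theo.main}. The appendices contain the calculations for the model and two elementary lemmas.
\end{itemize}

\section{Notation and Preliminaries}\label{sec.pre}

\subsection{Definitions and basic notation}
Throughout, $n\geq3$ and $d=n-1$. A \emph{compact domain} $\Sigma$ is a compact smooth $n$-manifold each of whose components has nonempty boundary. A minimal immersion of $\Sigma$ is understood to be defined and minimal on a slightly larger manifold.

Let $X$ be an immersion into $\RR^N$, not necessarily minimal. We write $A$ for its second fundamental form, $H$ for its mean curvature vector and $\Pi$ for the projection to its normal bundle. For a normal field $V$ put
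\[
\cL V=\Delta^\perp V+\sum_{i,j}\ang{A_{ij},V}A_{ij},\qquad
Q(V)=\int|\nabla^\perp V|^2-|\ang{A,V}|^2=\int|DV|^2-2|\ang{A,V}|^2 ,
\]
where $DV$ is the derivative of $V$ as a map to $\RR^N$. A minimal immersion is \emph{stable} if $Q\geq0$ on compactly supported normal fields. It is \emph{strictly stable} on a compact domain if the first Dirichlet eigenvalue of $Q$ is positive. This property is preserved by $C^2$-small changes of the immersion and of the domain. If $\sum\chi_i^2=1$, we have the localization formula
\begin{equation}\label{eq.ims}
Q(V)=\sum_iQ(\chi_iV)-\int\sum_i|\nabla\chi_i|^2|V|^2 .
\end{equation}

For normal fields with $|DV|$ small, let $\cH(V)=\Pi H(X+V)$. This is a quasilinear elliptic operator whose linearization at $0$ is $\cL$. It vanishes exactly where $H(X+V)$ does, because the normal spaces of $X$ and $X+V$ are close.

We use Aronszajn's unique continuation theorem \cite{Ar} in the following form: a solution of $\cL V=0$ on a connected manifold which vanishes on an open set vanishes identically. It implies that the Dirichlet eigenvalues of $Q$ strictly decrease when a collar is added to a compact domain.

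\subsection{Small deformations}
Fix $p>n$.

\begin{lemm}\label{lemm.onto}
Let $X$ be an immersion of a compact domain $\Sigma$. Then $\cL:W^{2,p}\to L^p$ has a bounded right inverse, so that $\cH$ is a submersion at $0$. Moreover, the solutions of $\cL V=0$ take arbitrary normal values at any two distinct interior points.
\end{lemm}

\begin{proof}
Since the Dirichlet problem is Fredholm, for the first claim it suffices to show that the range has trivial annihilator. An annihilator $U\in L^{p'}$, extended by zero, solves $\cL U=0$ on a larger domain. So $U=0$ by unique continuation.

Suppose that $V\mapsto\ang{V(x),v}+\ang{V(x'),v'}$ vanishes on $\ker\cL$, where $v,v'$ are normal vectors. By the first claim this functional equals $\int\ang{\cL V,U}$ for some $U\in L^{p'}$. The extension of $U$ by zero solves $\cL U=0$ away from $x$ and $x'$. Hence $U=0$ and $v=v'=0$.
\end{proof}

\begin{lemm}\label{lemm.embed}
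If $N>2n$, every minimal immersion $X:\Sigma\to\RR^N$ of a compact domain is a smooth limit of minimal embeddings.
\end{lemm}

\begin{proof}
The pairs $x\neq x'$ in $\Sigma$ with $X(x)=X(x')$ form a compact set. Apply Lemma \ref{lemm.onto} on a slightly larger domain. We get a finite-dimensional space of Jacobi fields which realizes arbitrary normal values at each of these pairs. By the implicit function theorem it is tangent to a family $X_u$ of minimal immersions with $X_0=X$. The map $(x,x',u)\mapsto X_u(x)-X_u(x')$ is a submersion near these pairs for small $u$, and no double points arise elsewhere. Since $N>2n$, Sard's theorem shows that $X_u$ is injective on $\Sigma$ for almost every small $u$.
\end{proof}

Topology is easy to add if one does not care where the new boundary lies.

\begin{lemm}\label{lemm.extend}
Let $\Sigma\subset\Int\Sigma'$ be compact domains such that every component of $\Sigma'\setminus\Sigma$ meets $\partial\Sigma'$. Let $X:\Sigma'\to\RR^N$ be an immersion which is minimal near $\Sigma$ and maps $\Sigma'\setminus\Int\Sigma$ into an open set $G$. Then there are minimal immersions $X':\Sigma'\to\RR^N$, arbitrarily close to $X$ in $C^\infty(\Sigma)$, which map $\Sigma'\setminus\Int\Sigma$ into $G$. If $X$ is strictly stable on $\Sigma$, they can be chosen strictly stable on $\Sigma'$.
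\end{lemm}

\begin{proof}
Add a thin collar to $\Sigma$ to get a domain $\Sigma^+$ on which $X$ is minimal, and strictly stable if it is so on $\Sigma$. By Lemma \ref{lemm.shrink} there are open sets $O_i\supset\Sigma^+$ with $\vol(O_i\setminus\Sigma^+)\to0$, and embeddings $\iota_i:\Sigma'\to O_i$ which are the identity on $\Sigma^+$.

Now $\mathbf 1_{O_i}H\to0$ in $L^p$. By Lemma \ref{lemm.onto} there are normal fields $V_i\to0$ in $W^{2,p}(\Sigma')$ with $\cH(V_i)=H-\mathbf 1_{O_i}H$. So $X+V_i$ is minimal on $O_i$. By elliptic regularity it is smooth there, and it converges smoothly to $X$ on $\Sigma$. We take $X'=(X+V_i)\circ\iota_i$ with $i$ large.

Suppose that $X$ is strictly stable on $\Sigma^+$ but infinitely many of these immersions are not. Then there are fields $U_i\in W^{1,2}_0(O_i)$, normal to $X+V_i$, with unit $L^2$ norm and $Q(U_i)\leq0$. The metrics converge uniformly and the second fundamental forms converge in $L^p$. As $p>n$, the Sobolev inequality bounds $U_i$ in $W^{1,2}$, and a subsequence converges weakly in $W^{1,2}$ and strongly in $L^{2p/(p-2)}$. The limit is nonzero and normal to $X$, vanishes almost everywhere outside $\Sigma^+$, and has $Q\leq0$. This is a contradiction.
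\end{proof}

\section{Geometry of the Model Submanifolds}\label{sec.model}

In this section constants depend only on $d$, unless stated otherwise. A \emph{wave system of order $J\geq2$} consists of numbers $a_1,\dots,a_K$ and unit vectors $\xi_1,\dots,\xi_K\in\RR^d$ such that
\begin{equation}\label{eq.wave}
\frac1d\sum_ka_k^2P(\xi_k)=\frac1{|\Sph^{d-1}|}\int_{\Sph^{d-1}}P
\quad\text{for all even polynomials $P$ of degree}\leq2J .
\end{equation}
The map $\Phi(y)=(a_ke^{i\xi_k\cdot y})_k$ from $\RR^d$ to $\CC^K=\RR^{2K}$ and its partial derivatives $\Phi_i$ then satisfy
\begin{equation}\label{eq.Phi}
|\Phi|^2=d,\qquad\ang{\Phi_i,\Phi_j}=\delta_{ij},\qquad\textstyle\sum_i\Phi_{ii}=-\Phi .
\end{equation}
Define functions $\rho>0$, $f$ and $z$ of $t\in\RR$ by
\begin{equation}\label{eq.ode}
f=\sqrt{1+\rho^2},\qquad\rho'=\sqrt{(1-f^{-2d})/d},\qquad z'=f^{-d},
\end{equation}
with $\rho(0)=1$ and $z-t\to0$ as $t\to-\infty$. For $t\leq0$, the functions $\rho$ and $z-t$ are $O(e^t)$ with all derivatives. For $t\geq1$, the functions $\rho-t/\sqrt d$ and $z$ are bounded with all derivatives in $\log t$. We put
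\[
r=\sqrt{1+t^2},\qquad q=f^{-2},\qquad\tau=1-q,\qquad\cs=f^{-d},\qquad\sn=\sqrt{1-\cs^2}=\sqrt d\,\rho' .
\]
The \emph{model} is the immersion
\[
Z(y,t)=\big(y,\,z(t),\,\rho(t)\Phi(y)\big)\in\RR^d\times\RR\times\CC^K\subset\RR^N .
\]
It is asymptotic to a flat half-space as $t\to-\infty$, and it opens like the cone over $\Phi$ as $t\to\infty$. Its metric is $\mathrm dt^2+f^2\mathrm dy^2$, and it is minimal. This and the formulas \eqref{eq.A}--\eqref{eq.lap} below are checked in Appendix \ref{app.A}.

A normal field with values in $\RR^d\times\RR\times\CC^K$ can be written $V=\alpha\nu_0+\sum\beta_i\nu_i+(0,0,w)$, where
\[
\nu_0=(0,-\sn,\cs\,\Phi/\sqrt d),\qquad\nu_i=(-\rho e_i,0,\Phi_i)/f,\qquad w\perp\Phi,\Phi_1,\dots,\Phi_d .
\]
Let $w_2$ be the projection of $w$ to the span of the trace-free combinations of the $\Phi_{ij}$. Then
\begin{align}
|\ang{A,V}|^2&=q\Big((d+1)\tau\cs^2\alpha^2+\tfrac2dq\sn^2|\beta|^2+\tfrac{2}{d+2}\tau|w_2|^2\Big),\label{eq.A}\\
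|\partial_tV|^2&=\alpha_t^2+|\beta_t|^2+|w_t|^2+q\Big(d\,\tau\cs^2\alpha^2+\tfrac1dq\sn^2|\beta|^2\Big),\label{eq.Vt}\\
|\partial_yV|^2&=\sn^2|\partial_y\alpha|^2+\tau|\partial_y\beta|^2+\Big|\partial_y\Big(\cs\,\alpha\Phi/\sqrt d+\sqrt q\textstyle\sum\beta_i\Phi_i+w\Big)\Big|^2,\label{eq.Vy}
\end{align}
and $|DV|^2=|\partial_tV|^2+q|\partial_yV|^2$. Since $\sn^2\leq d\,\tau$, we have $|A|^2\leq Cq\tau\leq Cr^{-2}$. The Laplacian of the model satisfies
\begin{equation}\label{eq.lap}
-\frac{\Delta f^{-\gamma}}{f^{-\gamma}}=\gamma q\Big(\tau+\frac{\sn^2}d\big(q-(1+\gamma)\tau\big)\Big),\qquad
\frac{\Delta\sn}{\sn}=q\cs^2\big(1-(d+2)\tau\big).
\end{equation}

We need two facts about compactly supported functions $v(t)$. For any positive $u(t)$, integration by parts gives
\begin{equation}\label{eq.ground}
\int|v'|^2f^d\dd t=G_u(v)-\int\frac{\Delta u}u|v|^2f^d\dd t,\qquad G_u(v):=\int u^2|(v/u)'|^2f^d\dd t .
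\end{equation}
We also have the Hardy inequality
\begin{equation}\label{eq.hardy}
\int|v'|^2f^d\dd t\geq c_H\int r^{-2}|v|^2f^d\dd t ,\qquad c_H>0.
\end{equation}
Indeed, on $[1,\infty)$ the weight is comparable to $t^d$ with $d\geq2$. The classical Hardy inequality applies there, and the left side also bounds $|v(1)|^2$. On $(-\infty,1]$ one applies the classical inequality to $v-v(1)$.

After a Fourier transform, $Q$ will be bounded below by a tridiagonal form, which we study first. Let $b_0=0$ and $b_j=j/(2j+d-2)\leq\frac12$ for $j\geq1$. Put
\begin{gather*}
D_0=\cs^2\big(1-(d+2)\tau\big),\quad D_1=q\Big(1-\frac{3\sn^2}d\Big),\quad D_2=1-\frac{4\tau}{d+2},\quad D_j=1\ \ (j\geq3),\\
\kappa_0^+=2q,\qquad\kappa_j^+=2(1-b_j)\ \ (j\geq1),\\
\kappa_0^-=0,\qquad\kappa_1^-=2\cs^2b_1,\qquad\kappa_2^-=2qb_2,\qquad\kappa_j^-=2b_j\ \ (j\geq3).
\end{gather*}
For $\ell\geq0$ and a real sequence $v=(v_0,v_1,\dots)$ with finitely many nonzero terms, let
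\[
\fm(v)=\sum_j(\ell^2+D_j)v_j^2-2\ell\sum_j\sqrt{\kappa_j^+\kappa_{j+1}^-}\;v_jv_{j+1}.
\]

\begin{lemm}\label{lemm.chain}
For each $\ell_0$ there is $c_1=c_1(d,\ell_0)>0$ such that, if $\ell\leq\ell_0$ and the $v_j$ are compactly supported Lipschitz functions of $t$, then
\[
I(v):=\int\big(|v'|^2+q\,\fm(v)\big)f^d\dd t\geq c_1\int r^{-2}|v|^2f^d\dd t .
\]
\end{lemm}

\begin{proof}
Let $\hat D_j=\kappa_j^++\kappa_j^--1$. Then $\hat D_0=2q-1$, $\hat D_1=1-2\sn^2/d$, and $\hat D_j=D_j$ for $j\geq2$. By \eqref{eq.lap} with $\gamma=d$ and $\gamma=1$,
\begin{equation}\label{eq.three}
-\frac{\Delta\cs}{\cs}=q(\hat D_0-D_0),\qquad-\frac{\Delta f^{-1}}{f^{-1}}=q(\hat D_1-D_1),\qquad-\frac{\Delta\sn}{\sn}=-qD_0 .
\end{equation}
(The functions $\cs$, $f^{-1}$ and $\sn$ are components of Jacobi fields induced by translations.) Let $\hat\fm$ be the form $\fm$ with each $D_j$ replaced by $\hat D_j$. Expanding the squares shows that
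\begin{align*}
\hat\fm(v)&=\sum_j\delta_j^2+(1-\ell^2)\sum_j(\kappa_j^+-1)v_j^2,&\delta_j&=\ell\sqrt{\kappa_j^+}\,v_j-\sqrt{\kappa_{j+1}^-}\,v_{j+1},&&\text{if }\ell\leq1,\\
\hat\fm(v)&=\sum_j\delta_j^2+(\ell^2-1)\sum_j(1-\kappa_j^-)v_j^2,&\delta_j&=\sqrt{\kappa_j^+}\,v_j-\ell\sqrt{\kappa_{j+1}^-}\,v_{j+1},&&\text{if }\ell>1 .
\end{align*}
We have $\kappa_j^-\leq1$ for all $j$ and $\kappa_j^+\geq1$ for $j\geq1$. With $\theta=\max(1-\ell^2,0)$, it follows that
\begin{equation}\label{eq.squares}
\hat\fm(v)\geq\delta_0^2+\delta_1^2+\theta\hat D_0v_0^2 .
\end{equation}
Apply \eqref{eq.ground} to $v_1$ with $u=f^{-1}$. For $v_0$, take $\theta$ times the identity with $u=\sn$ plus $1-\theta$ times the identity with $u=\cs$. Then \eqref{eq.three} and \eqref{eq.squares} give
\begin{equation}\label{eq.nonneg}
I(v)\geq\theta\,G_{\sn}(v_0)+\sum_{j\geq2}\int|v_j'|^2f^d\dd t+\int q(\delta_0^2+\delta_1^2)f^d\dd t .
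\end{equation}

We claim that for every $t_0$,
\begin{equation}\label{eq.local}
\int_{|t|\leq t_0}|v|^2\dd t\leq C(d,\ell_0,t_0)\,I(v).
\end{equation}
The terms with $j\geq2$ are controlled by \eqref{eq.nonneg} and \eqref{eq.hardy}. If $\ell\geq\frac12$, then $\delta_1$ and $v_2$ control $v_1$, and in turn $\delta_0$ and $v_1$ control $v_0$. If $\ell<\frac12$, then $\theta\geq\frac34$, and $G_\sn(v_0)$ controls $v_0$ because $\int_{-t_0}^\infty\sn^{-2}f^{-d}\dd t<\infty$. In that case $\delta_0$ and $v_0$ control $v_1$. This proves \eqref{eq.local}.

It remains to consider large $|t|$. For $t\leq0$ we have $\hat D_0\geq0$ and $\hat D_j-D_j=O(\tau)$, so $\fm(v)\geq-C\tau|v|^2$ by \eqref{eq.squares}. For $t\geq0$, the coefficients $D_0$, $D_1$ and those of $v_0v_1$ and $v_1v_2$ are $O(\sqrt q)$, while $\fm=\hat\fm\geq0$ on sequences with $v_0=v_1=0$. So $\fm(v)\geq-C\sqrt q\,|v|^2$ there, with $C=C(d,\ell_0)$. Hence $q\,\fm(v)\geq-\frac12c_Hr^{-2}|v|^2$ for $|t|\geq t_0$, if $t_0$ is large. By \eqref{eq.hardy},
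\[
I(v)\geq\frac{c_H}2\int r^{-2}|v|^2f^d\dd t-C\int_{|t|\leq t_0}|v|^2\dd t .
\]
Together with \eqref{eq.local} this proves the lemma.
\end{proof}

\begin{theo}[Strict stability of the model]\label{theo.stable}
There are $J=J(d)$ and $c_0=c_0(d)>0$ such that, for every wave system of order $J$ and every compactly supported normal field $V$ of $Z$ in $\RR^N$,
\[
Q(V)\geq c_0\int|DV|^2+r^{-2}|V|^2 .
\]
If $d\geq5$, one can take $J=2$.
\end{theo}

\begin{proof}
Since $|A|\leq C/r$, it suffices to bound $\int r^{-2}|V|^2$. Constant directions orthogonal to the image of $Z$ split off from $Q$, and for them \eqref{eq.hardy} applies. So we may assume that all $a_k\neq0$ and that $\RR^N=\RR^d\times\RR\times\CC^K$. Let $J\geq4$.

\emph{Step 1: Fourier transform.} Put $\xi_{-k}=-\xi_k$, and let $\mu$ be the probability measure on $\{\pm1,\dots,\pm K\}$ with mass $a_k^2/2d$ at each of $\pm k$. By \eqref{eq.wave} and symmetry, polynomials in $\xi$ of degree at most $2J$ have the same mean for $\mu$ as on $\Sph^{d-1}$. Therefore
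\[
L^2(\mu)=\mathcal P_0\oplus\dots\oplus\mathcal P_{J-1}\oplus\mathcal P_J ,
\]
where $\mathcal P_j$ for $j<J$ is an isometric copy of the spherical harmonics of degree $j$, and $\mathcal P_J$ is the orthogonal complement of these. For $\eta\in\RR^d$, multiplication by $\eta\cdot\xi$ maps $\mathcal P_j$ to $\mathcal P_{j-1}\oplus\mathcal P_{j+1}$ when $j<J$. For $j+1<J$, its component $\mathcal P_j\to\mathcal P_{j+1}$ has norm at most
\begin{equation}\label{eq.gegen}
|\eta|\sqrt{(1-b_j)b_{j+1}} .
\end{equation}
This is immediate for $j=0$. For $j\geq1$, the three-term recurrence for Gegenbauer polynomials shows that the squared singular values are of the form
\[
|\eta|^2\,\frac{(j+1)(j+d-2)-l(l+d-3)}{(2j+d)(2j+d-2)},\qquad l\in\{0,\dots,j\},
\]
and $l(l+d-3)\geq0$.

Represent $V$ by the function $\omega(y,t)\in L^2(\mu)$ defined by
\[
\alpha\Phi/\sqrt d+\textstyle\sum\beta_i\Phi_i+w=\big(a_ke^{i\xi_k\cdot y}\,\omega(k)/\sqrt d\,\big)_k,\qquad\omega(-k)=\overline{\omega(k)} .
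\]
Then $|\omega|=|V|$. The components $\omega_j\in\mathcal P_j$ with $j=0,1,2$ correspond to $\alpha$, $\beta$ and $w_2$, and differentiating the left side in $y$ corresponds to applying $\partial_y+i\xi$ to $\omega$. We take the Fourier transform in $y$, with dual variable $\eta$, and keep the letter $\omega$. By \eqref{eq.A}--\eqref{eq.Vy}, $Q(V)$ is the integral over $\eta$ of
\[
I_\eta(\omega)=\int\big(|\omega'|^2+q\,\fh(\omega)\big)f^d\dd t,\qquad
\fh(\omega)=|\eta|^2|\omega|^2+\sum_jD_j|\omega_j|^2+2\ang{(\eta\cdot\xi)\tilde\omega,\tilde\omega},
\]
where $\tilde\omega=\cs\,\omega_0+\sqrt q\,\omega_1+\omega_2+\dots+\omega_J$. The only negative contribution to $\fh$ comes from \eqref{eq.A}, so $\fh(\omega)\geq-C\tau|\omega|^2$. We must show that, uniformly in $\eta$,
\begin{equation}\label{eq.fibre}
I_\eta(\omega)\geq c\int r^{-2}|\omega|^2f^d\dd t .
\end{equation}
There is $\ell_0=\ell_0(d)$ such that $\fh\geq0$ for $|\eta|\geq\ell_0$, and then \eqref{eq.hardy} applies. So assume $\ell:=|\eta|\leq\ell_0$.

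\emph{Step 2: truncation in the degree.} If $\omega_J=0$, then \eqref{eq.gegen} gives $\fh(\omega)\geq\fm(v)$ for $v_j=|\omega_j|$, and \eqref{eq.fibre} follows from Lemma \ref{lemm.chain}. If $\omega_0=\omega_1=\omega_2=0$, then $\fh(\omega)=\int|\eta+\xi|^2|\omega|^2\dd\mu\geq0$, and \eqref{eq.fibre} follows from \eqref{eq.hardy}.

In general, let $\vartheta_j$ be $0$ for $j\leq2$ and increase linearly to $\vartheta_J=\pi/2$. The functions $\omega^a=\sum(\cos\vartheta_j)\omega_j$ and $\omega^b=\sum(\sin\vartheta_j)\omega_j$ are of the two kinds just treated. Since $\fh$ is tridiagonal and $1-\cos(\vartheta_{j+1}-\vartheta_j)\leq CJ^{-2}$, we have $\fh(\omega)\geq\fh(\omega^a)+\fh(\omega^b)-CJ^{-2}|\omega|^2$. With $c_2=\min(c_1,c_H)$ we get
\begin{equation}\label{eq.trunc}
I_\eta(\omega)\geq\int\big(c_2r^{-2}-CJ^{-2}q\big)|\omega|^2f^d\dd t .
\end{equation}

Choose $\chi_1^2+\chi_2^2=1$ with $\chi_1$ supported in $\{t\leq-t_1\}$, $\chi_2$ supported in $\{t\geq-t_1^2\}$, and $|\chi_i'|\leq C/(r\log t_1)$. Fix $t_1$ so large that $\sum|\chi_i'|^2\leq\frac14c_2r^{-2}$ and that $q\,\fh(\omega)\geq-\frac12c_2r^{-2}|\omega|^2$ for $t\leq-t_1$. Then \eqref{eq.fibre} holds for $\chi_1\omega$ with $c=c_2/2$. On $\{t\geq-t_1^2\}$ we have $q\leq Ct_1^4r^{-2}$. So by \eqref{eq.trunc} the same holds for $\chi_2\omega$, once $J$ is large. Localization as in \eqref{eq.ims} gives \eqref{eq.fibre} with $c=c_2/4$.

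\emph{Step 3: $J=2$ suffices for $d\geq5$.} Take $\gamma=(d+2)/2$ and $u=f^{-\gamma}$. By \eqref{eq.lap},
\[
-\frac{\Delta u}u=\gamma q\Big(\tau\cs^2+\frac{q\sn^2}d+\frac{d-4}{2d}\tau\sn^2\Big).
\]
We have $q\sn^2/d\geq\tau\cs^2$, $2\gamma>d+1$, $\gamma>2$ and $\gamma\frac{d-4}{2d}>\frac2{d+2}$. Comparison with \eqref{eq.A} gives $|\ang{A,V}|^2\leq-(1-\eps)\frac{\Delta u}u|V|^2$ for some $\eps=\eps(d)>0$. By Kato's inequality and \eqref{eq.ground}, $Q(V)\geq\eps\int(\partial_t|V|)^2$, and we conclude by \eqref{eq.hardy}.
\end{proof}

From now on $J=J(d)$ is fixed, and
\[
K=2n\binom{d+2J-1}{2J},\qquad N\geq N_0:=2K+2n .
\]
For $n\geq6$ we take $J=2$, so that $N_0=4n\binom{n+2}4+2n\leq n^5$.

\section{Extension of the Boundary}\label{sec.collar}

The following theorem is the main step towards Theorem \ref{theo.runge}. The function $h$ in it is arbitrary, and need not be small compared with the geometry of $X$.

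\begin{theo}\label{theo.collar}
Let $X:\Sigma\to\RR^N$ be a minimal immersion of a compact domain with boundary $Y$. Let $E\subset\Int\Sigma$ be compact and nonempty, let $h$ be a positive smooth function on $Y$, and let $\eps>0$. Then there are minimal immersions $X':\Sigma\to\RR^N$, arbitrarily close to $X$ in $C^\infty$ near $E$, such that:
\begin{enumerate}
\item $|X'|>|X|-\eps$ on $\Sigma$;
\item $\big||X'|^2-|X|^2-h^2\big|<\eps$ on $Y$;
\item the intrinsic distances satisfy $\dist_{X'}(E,Y)\geq\dist_X(E,Y)+\frac12\min h$;
\item $X'$ is strictly stable if $X$ is.
\end{enumerate}
\end{theo}

We make two harmless reductions. After adding an arbitrarily thin collar to $\Sigma$, we may assume that $0$ is not a Dirichlet eigenvalue of the Jacobi operator of $X$. After an arbitrarily small translation, we may assume that the position vector $X$ is nowhere tangent to $\Sigma$ along $Y$, since the affine tangent spaces along $Y$ fill a null set. Fix $R>\max h$. In this section constants may depend on $X$, on $R$ and on the choices made in the next paragraph, but not on the large parameter $\lambda$.

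\subsection{The approximate solution}
The vectors orthogonal to $T\Sigma$ and to $X$ form a bundle of rank $N-n-1\geq2K+d$ over the $d$-manifold $Y$. So it has $2K$ orthonormal sections $\mathbf e_k,\mathbf e_k'$. Let $a_k,S_k\in C^\infty(Y)$ be given by Lemma \ref{lemm.phases} for the induced metric $g_Y$, and put
\[
\Phi_\lambda=\sum_{k=1}^Ka_k\big(\cos(\lambda S_k)\,\mathbf e_k+\sin(\lambda S_k)\,\mathbf e_k'\big).
\]
Then $|\Phi_\lambda|^2=d$ and $\ang{\Phi_\lambda,X}=0$ on $Y$. We write $Y_\lambda=(Y,\lambda^2g_Y)$.

Let $(y,\sigma)$, $|\sigma|<3\delta$, be Fermi coordinates along $Y$, with $\sigma\leq0$ on $\Sigma$. Extend $\sigma$ smoothly to $\Sigma$ so that $\sigma<-2\delta$ outside this collar. Let $\hat\Sigma=\Sigma\cup(Y\times[0,\infty))$, with $\sigma$ the second coordinate on the added part. We put $t=\lambda\sigma$, so that $r$ and $f$ become functions on $\hat\Sigma$. Define $X_\lambda:\hat\Sigma\to\RR^N$ by
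\[
X_\lambda=\lambda X\big(y,z(t)/\lambda\big)+\rho(t)\Phi_\lambda(y)\quad\text{for }\sigma\geq-\delta,\qquad X_\lambda=\lambda X\quad\text{for }\sigma\leq-2\delta,
\]
and interpolate by a fixed cutoff function of $\sigma$. We measure derivatives with respect to the metric of $\lambda X$ on $\{t\leq0\}$, and with respect to $Y_\lambda$ and $f\partial_t$ on $\{t\geq0\}$. The following properties follow from the definition and Taylor's formula.
\begin{itemize}
\item[(G1)] On $\{t\leq0\}$, the map $X_\lambda-\lambda X$ is $O(e^t)$ with all derivatives.
\item[(G2)] On $\{t\geq1\}$, the derivatives of each positive order of $X_\lambda-t\Phi_\lambda/\sqrt d$ are bounded.
\item[(G3)] Let $y$ be normal coordinates on $Y_\lambda$ at a point $y_0$. There is a congruent copy $Z$ of the model for the wave system $(a_k(y_0),\nabla S_k(y_0))$ with the following property. On $\{|y|\leq\lambda^{1/4},\ t\geq-\lambda^{1/4}\}$, the derivatives of each positive order of $X_\lambda-Z$ are $O\big(f\,(1+|y|^2+\max(-t,0))/\lambda\big)$.
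\end{itemize}
In (G3), the factor $\RR^d\times\RR$ is the tangent space of $X$ at $y_0$. The factor $\CC^K$ is spanned by the pairs $\mathbf e_k(y_0),\mathbf e_k'(y_0)$, rotated through the angles $\lambda S_k(y_0)$.

It follows that $X_\lambda$ is an immersion. Its metric $g$ satisfies
\begin{equation}\label{eq.metric}
g=(1+o(1))\big(\mathrm dt^2+f^2\lambda^2g_Y\big)\quad\text{on }\{t\geq-\lambda^{1/4}\}.
\end{equation}
Since $r\leq C\lambda$ on $\Sigma$, it also follows that $|\nabla^kA|\leq C_kr^{-1-k}$ everywhere. In other words, $X_\lambda$ has bounded geometry at scale $r$. From now on $\cL$, $Q$, $H$ and $\Pi$ refer to $X_\lambda$.

Let $[V]_k(x)$ be the $C^{k,1/2}$ norm of $V$ on a ball of fixed small radius about $x$, in the metric $r(x)^{-2}g$. For normal fields on $\{t\leq R\lambda\}$ we use the norms
\[
\|V\|_\cX=\sup f^{-1}[V]_2,\qquad\|F\|_\cY=\sup r^3f^{-2}[F]_0 .
\]
We claim that
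\begin{equation}\label{eq.error}
\|H\|_\cY\leq C/\lambda .
\end{equation}
On $\{t\geq0\}$ we have $r\leq Cf$, and (G3) gives $[H]_0\leq C/(\lambda f)$. On $\{t\leq0\}$, let $B=X_\lambda-\lambda X$. As $X$ is minimal, $H=\int_0^1H'(\lambda X+uB)B\dd u$, where $H'$ is the linearization of the mean curvature operator. For $t\geq-\lambda^{1/4}$, the same expression for $Z$ and its asymptotic half-space vanishes. By Taylor's formula, the coefficients of $H'$ in the two expressions differ by $O(r/\lambda)$, and the two maps $B$ differ by $O(re^t/\lambda)$. So $H=O(re^t/\lambda)$ with all derivatives. For $t\leq-\lambda^{1/4}$, (G1) suffices. This proves \eqref{eq.error}.

\subsection{The linearized equation}
We fix the parameters
\[
T=\log\lambda,\qquad\Lambda=T^{n+2},\qquad L=\Lambda^{2n+3},\qquad L_1=\Lambda^2L ,
\]
which are all powers of $\log\lambda$. Unlabeled norms are $L^2$ norms for $g$. Note that $r\leq CLf$ on $\{t\geq-L\}$.

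\begin{lemm}\label{lemm.coercive}
For large $\lambda$, every normal field $U$ with compact support in $\{t>-L\}$ satisfies
\begin{equation}\label{eq.coercive}
Q(U)\geq c\big(\|DU\|^2+\|U/r\|^2\big).
\end{equation}
If $X$ is strictly stable, this holds for all compactly supported normal fields on $\hat\Sigma$.
\end{lemm}

\begin{proof}
Take a partition $\sum\chi_i^2=1$ on $Y_\lambda$, subordinate to balls of radius $\lambda^{1/4}$, with $\sum|\nabla\chi_i|_g^2\leq C\lambda^{-1/2}f^{-2}$. Project $\chi_iU$ to the normal bundle of the model in (G3) and apply Theorem \ref{theo.stable}. The errors from this comparison and from \eqref{eq.ims} total at most
\[
C\lambda^{-1/2}\big(\|DU\|^2+\|U/f\|^2\big)\leq C\lambda^{-1/2}L^2\big(\|DU\|^2+\|U/r\|^2\big).
\]
This proves the first claim.

Let $X$ be strictly stable. On fields vanishing on $Y$, its index form dominates a multiple of $\int|DU|^2$, and hence of $\int\sigma^{-2}|U|^2$ by Hardy's inequality. By scaling and (G1), \eqref{eq.coercive} holds for fields supported in $\{t\leq-L^{1/2}\}$. Combine the two regions by \eqref{eq.ims}, using cutoff functions with $|\nabla\chi_i|\leq C/(r\log L)$.
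\end{proof}

The energy estimate is not adapted to fields which grow linearly along the cone. We supplement it with a weighted estimate of Carleman type. Let $\mathcal O=\{-L<t<2R\lambda\}$.

\begin{lemm}\label{lemm.carleman}
For large $\lambda$, every normal field $U$ with compact support in $\mathcal O$ satisfies
\[
\|f^{n/2}DU\|+\|f^{n/2}r^{-1}U\|\leq\Lambda\,\|f^{n/2}r\,\cL U\| .
\]
\end{lemm}

\begin{proof}
First let $U$ be supported in $\{t\geq T^2\}$. Consider the cone $t\Phi_\lambda(y)/\sqrt d$. Its link has uniformly bounded geometry, and its operator $\cL_C$ has the form
\[
t^2\cL_C=(t\partial_t)^2+(n-2)\,t\partial_t+\mathcal J ,
\]
where $\mathcal J$ is a self-adjoint operator on the link. Let $u$ be a normal field on the cone with compact support in $\{1<t<2R\lambda\}$. In the variable $x=\log t$,
\[
t^{n+1}\cL_C(t^{1-n}u)=Pu:=u_{xx}-nu_x+(n-1+\mathcal J)u .
\]
We use norms for the product metric of the link with the $x$-axis. Pairing $Pu$ with $u_x$ gives $n\|u_x\|_{L^2}\leq\|Pu\|_{L^2}$. The support has length at most $2T$ in $x$. By the Poincar\'e inequality and elliptic estimates,
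\begin{equation}\label{eq.cone}
\|u\|_{W^{2,2}}\leq CT\|Pu\|_{L^2}.
\end{equation}
On $\{t\geq T^2\}$, identify the normal bundles of the cone and of $X_\lambda$ by orthogonal projection. By (G2), replacing $\cL_C$ by $\cL$ changes $P$ by a second order operator with coefficients $O(1/t)=O(T^{-2})$. This can be absorbed in \eqref{eq.cone}. Written for $U=t^{1-n}u$, the resulting inequality is the lemma with $CT$ in place of $\Lambda$.

For general $U$, let $m=\|f^{n/2}r\cL U\|$. Lemma \ref{lemm.coercive} gives $\|DU\|+\|U/r\|\leq C\|r\cL U\|\leq Cm$. So the part of the left side coming from $\{t\leq2T^2\}$ is at most $CT^nm$. Apply the first case to $\chi U$, where $\chi(t)$ rises from $0$ to $1$ on $[T^2,2T^2]$. This bounds the remaining part by $CT^{n+1}m$, and $CT^{n+1}\leq\Lambda$ for large $\lambda$.
\end{proof}

\begin{lemm}\label{lemm.inverse}
For large $\lambda$, the operator $\cL$ on $\{t\leq R\lambda\}$ has a linear right inverse $\mathcal G$ with $\|\mathcal GF\|_\cX\leq T^{C}\|F\|_\cY$.
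\end{lemm}

\begin{proof}
Let $\|F\|_\cY=1$. Extend $F$ to $\{t\leq2R\lambda\}$ by a uniformly bounded linear extension operator, for instance by reflection in $\log t$ followed by $\Pi$.

\emph{Step 1: solving on $\mathcal O$.} Take a maximal $L_1$-separated set $\{y_i\}$ in $Y_\lambda$, and a partition of unity $\chi_i$ subordinate to the balls of radius $2L_1$ about its points. Since $L_1\ll\lambda$, there are smooth functions $\psi_i$ on $Y_\lambda$ with
\[
|\psi_i-\dist(\cdot,y_i)/L_1|\leq C,\qquad|\nabla\psi_i|\leq C/L_1,\qquad|\nabla^2\psi_i|\leq C/L_1^2 .
\]
Regarded as functions on $(\mathcal O,g)$, they satisfy $r|\nabla\psi_i|+r^2|\Delta\psi_i|\leq CL/L_1=C\Lambda^{-2}$. So when Lemma \ref{lemm.carleman} is applied to $e^{-\psi_i}U$, the commutator terms can be absorbed. For $U$ compactly supported in $\mathcal O$ we get
\[
\|e^{-\psi_i}f^{n/2}r^{-1}U\|\leq2\Lambda\,\|e^{-\psi_i}f^{n/2}r\,\cL U\| .
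\]
Apply the Riesz representation theorem to the functional $\cL U\mapsto\int\ang{\chi_iF,U}$. It gives a weak solution of $\cL V_i=\chi_iF$ on $\mathcal O$, depending linearly on $F$, with
\[
\|e^{\psi_i}f^{-n/2}r^{-1}V_i\|\leq2\Lambda\,\|e^{\psi_i}f^{-n/2}r\,\chi_iF\|\leq C\Lambda\,(TL_1^d)^{1/2}.
\]
Here we used \eqref{eq.metric} and $\int_{-L}^{2R\lambda}f^3r^{-4}\dd t\leq CT$.

Let $V=\sum V_i$, so that $\cL V=F$ on $\mathcal O$. Balls in $Y_\lambda$ have uniformly polynomial volume growth, so $\sum e^{-\psi_i}\leq C$. Hence over each ball of radius $L_1$ in $Y_\lambda$, the $L^2$ norm of $f^{-n/2}r^{-1}V$ is at most $C\Lambda^nT^{1/2}L^{d/2}$. A small ball at scale $r$ lies over a ball of radius $Cr/f\leq L_1$ in $Y_\lambda$. The interior Schauder estimates therefore give
\begin{equation}\label{eq.V}
[V]_2\leq\Lambda^{n+1}L^{d/2}\,f\,(f/r)^{(n-2)/2}\quad\text{on }\{-L/2\leq t\leq R\lambda\}.
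\end{equation}
In particular $[V]_2\leq C\Lambda^{n+1}L^{1/2}$ for $-L/2\leq t\leq-L/4$.

Let $\zeta(t)$ rise from $0$ to $1$ on this last interval. By \eqref{eq.V}, $\|\zeta V\|_\cX\leq T^C$. The remainder
\[
F_1=F-\cL(\zeta V)=(1-\zeta)F-[\cL,\zeta]V
\]
is supported in $\{t\leq-L/4\}$, and
\begin{equation}\label{eq.F1}
m:=\|F_1\|_\cY\leq C\Lambda^{n+1}L^{3/2}.
\end{equation}

\emph{Step 2: solving on $\Sigma$.} Let $\cL_0=\Delta_0^\perp+\mathcal A_0$ be the Jacobi operator of $\lambda X$ on $\Sigma$, let $\Delta_0$ be its scalar Laplacian, and let $\Pi_0$ be its normal projection. Let $U$ solve $\cL_0U=\Pi_0F_1$ with $U=0$ on $Y$. We claim that
\begin{equation}\label{eq.U}
|U|\leq Cm\,\varphi,\qquad\varphi:=\frac1L-\frac1{L+|t|}\leq\min\Big(\frac{|t|}{L^2},\frac1L\Big).
\end{equation}
We have $|F_1|\leq Cm(L+|t|)^{-3}$. A direct computation gives $-\Delta_0\varphi\geq(L+|t|)^{-3}$ on a fixed collar of $Y$, and $|\Delta_0\varphi|\leq C\lambda^{-3}$ elsewhere. Let $\varphi_0$ solve $-\Delta_0\varphi_0=\lambda^{-3}$ with zero boundary values. By scaling, $0\leq\varphi_0\leq C|t|/\lambda^2\leq C\varphi$.

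Let $U_1$ be the Dirichlet solution of $\Delta_0^\perp U_1=\Pi_0F_1$. Kato's inequality and comparison with $Cm(\varphi+C\varphi_0)$ give $|U_1|\leq Cm\varphi$. The difference $U-U_1$ solves $\cL_0(U-U_1)=-\mathcal A_0U_1$ and vanishes on $Y$. We rescale to the fixed immersion $X$, whose Dirichlet problem is invertible, and use the $C^1$ estimate. This gives $|U-U_1|\leq C(\sup|U_1|)|t|/\lambda\leq Cm\varphi$, which proves \eqref{eq.U}.

By the Schauder estimates, $[U]_2\leq Cm\min(r/L^2,1/L)$ on $\{t\leq-1\}$. Let $\zeta_0(t)$ fall from $1$ to $0$ on $[-2,-1]$, and put $\hat U=\Pi(\zeta_0U)$. Then $\|\hat U\|_\cX\leq T^C$. The field $\cL\hat U-F_1$ vanishes for $t\geq-1$. For $t\leq-1$, (G1) gives
\[
[\cL\hat U-F_1]_0\leq Ce^{t/2}\big([U]_2+[F_1]_0\big)\leq Ce^{t/2}\,r\,m/L^2 .
\]

By \eqref{eq.F1}, the linear map $\mathcal G_0F=\zeta V+\hat U$ therefore satisfies
\[
\|\mathcal G_0F\|_\cX\leq T^C,\qquad\|\cL\mathcal G_0F-F\|_\cY\leq C\Lambda^{n+1}L^{-1/2}=C\Lambda^{-1/2}\leq\tfrac12 .
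\]
We take $\mathcal G=\mathcal G_0(\cL\mathcal G_0)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.collar}]
Write $\Pi H(X_\lambda+V)=H+\cL V+\mathcal N(V)$. After rescaling by $1/r(x)$ near a point $x$, the immersion $X_\lambda$ has bounded geometry, and $V$ has $C^{2,1/2}$ norm at most $(f/r)\|V\|_\cX\leq C\|V\|_\cX$. The remainder $\mathcal N$ is quadratic, and $r^{-1}(f/r)^2=f^2r^{-3}$. So for $V,V'$ small in $\cX$,
\[
\|\mathcal N(V)-\mathcal N(V')\|_\cY\leq C\big(\|V\|_\cX+\|V'\|_\cX\big)\|V-V'\|_\cX .
\]
By \eqref{eq.error} and Lemma \ref{lemm.inverse}, the map $V\mapsto-\mathcal G(H+\mathcal N(V))$ is a contraction of a ball of radius $T^C/\lambda$. Its fixed point $V$ gives a minimal immersion
\[
\hat X=\lambda^{-1}(X_\lambda+V)\quad\text{of }\{\sigma<R\}\subset\hat\Sigma ,
\]
which is smooth by elliptic regularity. As $\lambda\to\infty$, both $|V|/\lambda$ and $[V]_2/r$ tend to zero uniformly. This has the following consequences.
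\begin{itemize}
\item $\hat X\to X$ uniformly on $\Sigma$, and smoothly on compact subsets of $\Int\Sigma$.
\item For $0\leq\sigma<R$ we have $\hat X=X(y)+\sigma\Phi_\lambda(y)/\sqrt d+o(1)$. Hence $|\hat X|^2=|X(y)|^2+\sigma^2+o(1)$.
\item By (G1) and \eqref{eq.metric}, the metric of $\hat X$ is at least $1-o(1)$ times that of $X$ on $\Sigma$, and at least $(1-o(1))\,\mathrm d\sigma^2$ on $\{\sigma\geq0\}$.
\item If $X$ is strictly stable, then \eqref{eq.coercive} persists for $X_\lambda+V$, because the form $Q$ changes by $o(1)(\|DU\|^2+\|U/r\|^2)$.
\end{itemize}
Choose a diffeomorphism from $\Sigma$ onto $\Sigma\cup\{0\leq\sigma\leq h(y)\}$ which is the identity outside a collar of $Y$ and preserves $y$ in this collar. Take the collar to miss a neighborhood of $E$, and so thin that $|X(y,\sigma)-X(y,0)|<\eps/4$ in it. For large $\lambda$, the composition $X'$ of this diffeomorphism with $\hat X$ satisfies (1)--(4).
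\end{proof}

\section{Realization of Topology}\label{sec.top}

\begin{proof}[Proof of Theorem \ref{theo.runge}]
Exhaust $M$ by compact domains $\Sigma_j\subset\Int\Sigma_{j+1}$, $j\geq0$, whose complements have no component with compact closure. Such domains are obtained from arbitrary ones by filling in those components. Then each component of $\Sigma_{j+1}\setminus\Sigma_j$ meets $\partial\Sigma_{j+1}$.

After an arbitrarily small translation we have $0\notin X_0(\partial\Sigma_0)$. Choose $0<\varrho_0<\varrho_1<\cdots$ tending to the radius of $\Omega$, which is $1$ or $\infty$, with $\varrho_0<|X_0|<\varrho_1$ on $\partial\Sigma_0$. We construct minimal immersions $X_j:\Sigma_j\to\RR^N$ such that for all $j\geq0$:
\begin{enumerate}
\item[(a)] $\varrho_j<|X_j|<\varrho_{j+1}$ on $\partial\Sigma_j$, and $X_j$ is strictly stable if $X_0$ is;
\item[(b)] $X_{j+1}$ is an embedding, and is as close to $X_j$ in $C^{j+2}(\Sigma_j)$ as we wish;
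\item[(c)] $|X_{j+1}|>\varrho_j$ on $\Sigma_{j+1}\setminus\Int\Sigma_j$, and $\dist_{X_{j+1}}(\Sigma_j,\partial\Sigma_{j+1})>1$.
\end{enumerate}

Suppose that $X_j$ is given. The shell $G=\{\varrho_j<|x|<\varrho_{j+1}\}$ is $(N-2)$-connected, and $N>2n$. By obstruction theory and general position, the germ of $X_j$ along $\Sigma_j$ extends to a smooth immersion of $\Sigma_{j+1}$ which maps $\Sigma_{j+1}\setminus\Int\Sigma_j$ into $G$. By Lemma \ref{lemm.extend} we can replace it by a minimal immersion with the same property.

Next, for a large integer $k$, apply Theorem \ref{theo.collar} $k$ times in succession, with $E=\Sigma_j$, $h=4/k$ and $\eps$ very small. The distance from $\Sigma_j$ to $\partial\Sigma_{j+1}$ becomes at least $2$. On the boundary, the square of the norm grows by $16/k$, up to an arbitrarily small error. So the boundary is still mapped into $G$ if $k$ is large. Call the result $\tilde X$.

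Choose $\varrho\in(\varrho_{j+1},\varrho_{j+2})$ and apply Theorem \ref{theo.collar} once more, with $h=(\varrho^2-|\tilde X|^2)^{1/2}$. Finally perturb the result to an embedding by Lemma \ref{lemm.embed}. Each of these steps preserves strict stability, and the resulting $X_{j+1}$ satisfies (a)--(c).

Being an embedding of $\Sigma_j$, and the inequalities and strict stability in (a) and (c), are open conditions in $C^2$. We may therefore choose the approximations in (b) so close that $X_j$ converges smoothly on compact sets to a map $X_\infty:M\to\RR^N$ which satisfies all of these conditions, and which is as close to $X_0$ in $C^\infty(\Sigma_0)$ as we wish. Then $X_\infty$ is an injective minimal immersion, and it is stable if $X_0$ is strictly stable. By (a) and the maximum principle, its image lies in $\Omega$. By (c) it is proper in $\Omega$, hence an embedding, and every divergent path has infinite length.
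\end{proof}

\begin{proof}[Proof of Theorem \ref{theo.main}]
Let $\Sigma_0$ be a closed coordinate ball in $M$, and let $X_0$ map it to a flat disc, which is strictly stable. Apply Theorem \ref{theo.runge} with $\Omega=\RR^N$. The bound for $N_0$ was obtained at the end of \S\ref{sec.model}.
\end{proof}

\appendix

\section{Calculations for the Model}\label{app.A}

We have $Z_t=(0,\cs,\sn\,\Phi/\sqrt d)$ and $Z_i=(e_i,0,\rho\Phi_i)$. By \eqref{eq.Phi} the metric is $\mathrm dt^2+f^2\mathrm dy^2$, so $\Delta=f^{-d}\partial_tf^d\partial_t+q\Delta_y$. Differentiating \eqref{eq.ode} gives
\[
f'/f=q\rho\rho',\qquad\rho''=q\cs^2\rho,\qquad\Delta\rho=q\cs^2\rho+q\sn^2\rho=q\rho .
\]
Hence $y$, $z$ and $\rho\Phi$ are harmonic, and $Z$ is minimal.

Put $\varkappa=\sqrt d\,q\cs\rho$, so that $\sn'=\varkappa\cs$, $\cs'=-\varkappa\sn$ and $\varkappa^2=d\,q\tau\cs^2$. Then
\[
\partial_t\nu_0=-\varkappa Z_t,\qquad\partial_t\nu_i=-q\rho'\,Z_i/f .
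\]
This gives \eqref{eq.Vt}. Formula \eqref{eq.Vy} is read off from the three components of $V$.

The last two identities in \eqref{eq.Phi} give $\ang{\Phi_{ij},\Phi_l}=0$ and $\sum_i\ang{\Phi_{ii},w}=0$. The first two give $\ang{\Phi_{ij},\Phi}=-\delta_{ij}$. In the orthonormal frame $Z_t$, $Z_i/f$, the components of $\ang{A,V}$ are therefore
\[
\ang{A_{tt},V}=\varkappa\alpha,\qquad\ang{A_{ti},V}=q\rho'\beta_i,\qquad\ang{A_{ij},V}=-\frac{\varkappa\alpha}d\,\delta_{ij}+q\rho\ang{\Phi_{ij},w}.
\]
For a trace-free symmetric matrix $B$, \eqref{eq.wave} with $P(\xi)=B(\xi,\xi)^2$ gives
\[
\Big|\sum_{i,j}B_{ij}\Phi_{ij}\Big|^2=d\cdot\frac{2|B|^2}{d(d+2)}=\frac{2|B|^2}{d+2}.
\]
So $\sum\ang{\Phi_{ij},w}^2=\frac2{d+2}|w_2|^2$, and \eqref{eq.A} follows.

Finally, $\Delta f^2=2\tau+2\sn^2/d$ and $|\nabla\log f|^2=q\tau\sn^2/d$. Thus
\[
\Delta\log f=q\Big(\tau+\frac{\sn^2}d(q-\tau)\Big),
\]
which gives the first formula in \eqref{eq.lap}. The second follows by differentiating $f^d\sn'=\sqrt d\,\rho f^{-d-2}$.

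\section{Lemmas on Phase Functions and Domains}\label{app.B}

The first lemma is a variant of Nash's decomposition of a metric into squares of one-forms \cite{Na}.

\begin{lemm}\label{lemm.phases}
Let $Y$ be a closed Riemannian $d$-manifold, let $\mathsf D=\binom{d+2J-1}{2J}$ and $K=2(d+1)\mathsf D$. There are $a_k,S_k\in C^\infty(Y)$, $1\leq k\leq K$, such that $|\nabla S_k|=1$ on the support of $a_k$, and the pairs $(a_k,\nabla S_k)$ with $a_k\neq0$ form a wave system of order $J$ in every tangent space.
\end{lemm}

\begin{proof}
The even polynomials of degree at most $2J$ restrict to a space of dimension $\mathsf D$ on $\Sph^{d-1}$. Consider the affine space of linear functionals on it which take the value $1$ on the constant $1$. The mean value is positive on every nonzero nonnegative polynomial. So it is an interior point of the convex hull of the point evaluations. By Steinitz's theorem on convex hulls, it is interior to the convex hull of at most $2\mathsf D$ of them. Thus it is a combination, with positive coefficients, of evaluations at unit vectors $\xi_1,\dots,\xi_{2\mathsf D}$ (repetitions allowed), and these evaluations span the dual space.

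Given $y_0\in Y$, identify $T_{y_0}Y$ with $\RR^d$. Let $S_k$ be signed distance functions from small hypersurfaces through $y_0$, with $\nabla S_k(y_0)=\xi_k$. By the spanning property, the linear system \eqref{eq.wave} for the vectors $\nabla S_k(y)$ has a smooth positive solution $a_k^2(y)$ near $y_0$.

The open cover of $Y$ so obtained has a finite refinement consisting of $d+1$ families, each made of open sets with disjoint closures. Take a subordinate partition $\sum\chi_l^2=1$ and multiply the local amplitudes by the $\chi_l$. Within each family, merge the functions with the same index $k$, and extend the phases arbitrarily away from the supports. The identity \eqref{eq.wave} is preserved because it is linear in the $a_k^2$.
\end{proof}

\begin{lemm}\label{lemm.shrink}
Let $\Sigma^+\subset\Int\Sigma'$ be compact Riemannian domains such that every component of $\Sigma'\setminus\Sigma^+$ meets $\partial\Sigma'$. For each $\eps>0$ there are an open set $O$ with $\Sigma^+\subset O\subset\Int\Sigma'$ and $\vol(O\setminus\Sigma^+)<\eps$, and an embedding $\Sigma'\to O$ which is the identity on $\Sigma^+$.
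\end{lemm}

\begin{proof}
By Vitali's covering theorem, there are finitely many disjoint small closed balls in $\Int\Sigma'\setminus\Sigma^+$ which leave uncovered a volume less than $\eps$. Let $O$ be their complement in $\Int\Sigma'$. Since $n\geq3$, we can join the balls to $\partial\Sigma'$ by disjoint embedded arcs, each of which avoids $\Sigma^+$ and the other balls. The union of $\partial\Sigma'$, the arcs and the balls has a thin regular neighborhood which is a collar of $\partial\Sigma'$ and misses $\Sigma^+$. Pushing $\Sigma'$ off this collar gives the embedding.
\end{proof}

\begin{thebibliography}{AFL20}

\bibitem[AF15]{AF} A. Alarc\'on and F. Forstneri\v c, \emph{The Calabi--Yau problem, null curves, and Bryant surfaces}, Math. Ann. \textbf{363} (2015).

\bibitem[AFL16]{AFL1} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, \emph{Embedded minimal surfaces in $\RR^n$}, Math. Z. \textbf{283} (2016).

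\bibitem[AFL20]{AFL2} A. Alarc\'on, F. Forstneri\v c and F. J. L\'opez, \emph{New complex analytic methods in the study of non-orientable minimal surfaces in $\RR^n$}, Mem. Amer. Math. Soc. \textbf{264} (2020).

\bibitem[AL12]{AL} A. Alarc\'on and F. J. L\'opez, \emph{Minimal surfaces in $\RR^3$ properly projecting into $\RR^2$}, J. Differential Geom. \textbf{90} (2012).

\bibitem[And84]{An} M. T. Anderson, \emph{The compactification of a minimal submanifold in Euclidean space by the Gauss map}, preprint, 1984.

\bibitem[AP03]{AP} C. Arezzo and F. Pacard, \emph{Complete, embedded, minimal $n$-dimensional submanifolds in $\CC^n$}, Comm. Pure Appl. Math. \textbf{56} (2003).

\bibitem[Aro57]{Ar} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. \textbf{36} (1957).

\bibitem[AM26]{AM} S. Aryan and A. D. McWeeney, \emph{On the Calabi--Yau conjectures for minimal hypersurfaces in higher dimensions}, arXiv:2602.16048.

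\bibitem[CSZ97]{CSZ} H.-D. Cao, Y. Shen and S. Zhu, \emph{The structure of stable minimal hypersurfaces in $\RR^{n+1}$}, Math. Res. Lett. \textbf{4} (1997).

\bibitem[CO67]{CO} S.-S. Chern and R. Osserman, \emph{Complete minimal surfaces in euclidean $n$-space}, J. Analyse Math. \textbf{19} (1967).

\bibitem[CKM17]{CKM} O. Chodosh, D. Ketover and D. Maximo, \emph{Minimal hypersurfaces with bounded index}, Invent. Math. \textbf{209} (2017).

\bibitem[CL24]{CL} O. Chodosh and C. Li, \emph{Stable minimal hypersurfaces in $\RR^4$}, Acta Math. \textbf{233} (2024).

\bibitem[CM08]{CM} T. H. Colding and W. P. Minicozzi II, \emph{The Calabi--Yau conjectures for embedded surfaces}, Ann. of Math. \textbf{167} (2008).

\bibitem[DZ26]{DZ} Q. Ding and L. Zhang, \emph{Topology of complete minimal submanifolds in $\RR^{n+m}$ with finite total curvature}, arXiv:2602.12646.

\bibitem[FP00]{FP} S. Fakhi and F. Pacard, \emph{Existence result for minimal hypersurfaces with a prescribed finite number of planar ends}, Manuscripta Math. \textbf{103} (2000).

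\bibitem[For17]{Fo} F. Forstneri\v c, \emph{Stein manifolds and holomorphic mappings}, second edition, Springer, 2017.

\bibitem[GW75]{GW} R. E. Greene and H. Wu, \emph{Embedding of open Riemannian manifolds by harmonic functions}, Ann. Inst. Fourier \textbf{25} (1975).

\bibitem[HL71]{HL} W.-Y. Hsiang and H. B. Lawson, \emph{Minimal submanifolds of low cohomogeneity}, J. Differential Geom. \textbf{5} (1971).

\bibitem[Jon79]{Jo} P. W. Jones, \emph{A complete bounded complex submanifold of $\CC^3$}, Proc. Amer. Math. Soc. \textbf{76} (1979).

\bibitem[Loh94]{Lo} J. Lohkamp, \emph{Metrics of negative Ricci curvature}, Ann. of Math. \textbf{140} (1994).

\bibitem[Nad96]{Nad} N. Nadirashvili, \emph{Hadamard's and Calabi--Yau's conjectures on negatively curved and minimal surfaces}, Invent. Math. \textbf{126} (1996).

\bibitem[Nas54]{Na} J. Nash, \emph{$C^1$ isometric imbeddings}, Ann. of Math. \textbf{60} (1954).

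\bibitem[Son23]{So} A. Song, \emph{Morse index, Betti numbers, and singular set of bounded area minimal hypersurfaces}, Duke Math. J. \textbf{172} (2023).

\end{thebibliography}

\end{document}
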